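\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbf H}
\newcommand{\calA}{\mathcal A}
\newcommand{\calK}{\mathcal K}
\newcommand{\calP}{\mathcal P}
\newcommand{\sfC}{\mathsf C}
\newcommand{\sfE}{\mathsf E}
\newcommand{\h}{\mathfrak h}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{further}{\sc Further study}

\title[Planar non-formality in all dimensions]{Planar non-formality of the little discs operads and Vassiliev's collapse conjecture}
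\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Operad, formality, space of knots, graph complex}

\begin{document}

\begin{abstract}
We prove that, for every $n\ge3$, the chain operad of little $n$-discs is not formal over the integers or in characteristic $2$, even when the actions of the symmetric groups are forgotten. The obstruction is the first possible higher differential of Sinha's spectral sequence, which we show to be nonzero modulo $2$ in every dimension. It follows that Vassiliev's spectral sequence for long knots in $\RR^n$ does not collapse modulo $2$ for any $n\ge4$. This disproves his splitting conjecture in all these dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

An operad carries two kinds of structure: partial compositions and actions of the symmetric groups. Over a general ring, each of them has a homotopy theory of its own. Dehling and Vallette \cite{DV} introduced higher homotopy operads, in which both are relaxed, and showed that such a structure transfers to homology. The transferred operations are indexed by planar trees decorated with permutations. Those without permutations record the homotopy type of the underlying nonsymmetric, or \emph{planar}, operad.

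The basic test case is the little $n$-discs operad. It is formal in characteristic $0$ \cite{Ko,Ta,LV}. In positive characteristic it is not, for a simple reason: its components are already not formal as complexes of representations of the symmetric groups, see \cite{CH}. The real question, raised in \cite{Sa}, is whether the symmetric groups are the only cause. It is tied to knot theory. Vassiliev \cite{Va} constructed a spectral sequence converging, for $n\ge4$, to the homology of the space $\Emb_n$ of long knots in $\RR^n$. He conjectured that the underlying filtration splits, which would imply collapse over every ring, see \cite[\S0.2]{Tu1}. Lambrechts, Turchin and Voli\'c \cite{LTV} deduced the rational collapse from formality, through Sinha's spectral sequence \cite{Si}, and asked about the integral case.

We answer these questions in the negative. For degree reasons, the first differential of Sinha's spectral sequence that can be nonzero after $d^1$ is $d^n$.

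\begin{theorem}\label{thm:Sinha}
For every $n\ge2$, the differential $d^n$ of Sinha's mod $2$ homology spectral sequence for long knots modulo immersions in $\RR^n$ is nonzero.
\end{theorem}

\begin{theorem}\label{thm:Formal}
Let $n\ge3$ and let $R$ be a commutative ring in which $2$ is not invertible. The operad of $R$-valued chains on the little $n$-discs operad is not formal as a planar operad.
\end{theorem}

So, in characteristic $2$, every transferred higher homotopy operad structure on the homology of little $n$-discs has a nonzero operation indexed by a tree with at least three vertices and no permutation.

\begin{theorem}\label{thm:Vassiliev}
For every $n\ge4$, Vassiliev's spectral sequence for $H_*(\Emb_n;\FF_2)$ does not collapse at its first page. In particular, the filtration of the resolved discriminant does not split, even stably.
\end{theorem}

Here is what was known. For $n=2$, Salvatore \cite{Sa} proved planar non-formality in characteristic $2$, and Moriya \cite{Mo} computed nonzero differentials in characteristics $2$ and $3$. For $n=3$, Marino and Salvatore \cite{MS} found a nonzero $d^3$ by computer and asked what happens in higher dimensions. The cases $n=2,3$ of Theorem~\ref{thm:Sinha} are thus due to these authors. In the opposite direction, Boavida de Brito and Horel \cite{BH} proved formality in a range of degrees, which is empty at the prime $2$. To our knowledge, no nonzero higher differential was known for any $n\ge4$.

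\smallskip

The proof has three steps. First, modulo $2$ the second page $A$ does not depend on $n$, and $d^n=\ad_w^{n-1}(o)$ for two operators $o,w$ on $A$ which do not depend on $n$ either. Second, we represent classes in $A$ by graphs. Suppose that a small graph with an involution is glued into a ``background'' which is symmetric up to sufficiently many coherent homotopies. A localization argument then reduces the weight of $d^n$, for even $n$, to that of $d^2$, which we compute. Third, we construct such backgrounds. We find diagrams which commute with everything up to a filtration, and we raise them to a large power of $2$.

Several tools are borrowed. The graph complex is Kontsevich's \cite{Ko}, and Lemma~\ref{lem:Rigid} adapts the induction of \cite{LV}. We use the twisting of operads \cite{Wi}, the $\mathfrak{gl}_N$ weight system \cite{BN}, Vogel's observation that two-legged diagrams slide through vertices \cite{Vo}, and the encoding of hairs by polynomials as in \cite{GK}. Descriptions of knot spaces by Thom spaces, in the spirit of Section~1, appear in \cite{Va,Mo}.

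\subsection*{Layout}
Section~1 computes $d^n$ and Section~2 sets up the graph models. Section~3 contains the localization argument and Section~4 constructs the backgrounds. The three theorems are proved in Section~5.

\subsection*{Conventions}
In Sections~1--4 we work over the field $\KK=\FF_2(N)$ of rational functions. We write $\ad_w(o)=wo+ow$. For a real vector space $L$, let $\Lambda(L)$ be the $\KK$-vector space spanned by the two orientations of $\det L$. It is a free module of rank one over $\Lambda=\KK[\mathbb Z/2]$, and there is a natural exact sequence
\begin{equation}\label{eq:or}
0\to\KK\to\Lambda(L)\to\KK\to0 .
\end{equation}
All the connecting maps induced by \eqref{eq:or} are denoted by $w$. They satisfy the Leibniz rule with respect to $\Lambda$-bilinear pairings.

\section{The first higher differential}

In this section, we isolate the dependence of $d^n$ on $n$. We write $d=n-1$ and $\RR^n=\RR\times\RR^d$, and call the two factors vertical and horizontal.

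\subsection{Two operators on the second page}
The Kontsevich space $\calK_n(k)$ is the closure of the set of families of directions $\theta_{ij}=(x_i-x_j)/|x_i-x_j|$ of configurations of $k$ points in $\RR^n$. These spaces form an operad weakly equivalent to the little $n$-discs operad. They also form a cosimplicial space, whose cofaces double a point, or add one at infinity, in the vertical direction \cite{Si,LTV}. Sinha's spectral sequence is the homology spectral sequence of this cosimplicial space.

The cohomology of $\calK_n(k)$ is generated by classes $\omega_{ij}$ of degree $d$, subject to Arnold's relations. A basis is given by the monomials $\omega_f$ indexed by \emph{increasing forests}, that is graphs on $\{1,\dots,k\}$ in which each vertex has at most one smaller neighbour. The homology is the Poisson operad $P(k)=\bigoplus_\pi P(\pi)$, where $\pi$ runs over the partitions of $\{1,\dots,k\}$ and records the components of $f$. Let $\RR^\pi\subset\RR^k$ consist of the vectors constant on each block, and set $L(\pi)=\RR^k/\RR^\pi$. The \emph{weight} of $\pi$ is $\dim L(\pi)$.

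Let $A=\bigoplus_jA_j$ be the homology of the cosimplicial module $P$, graded by weight. We give an element of weight $j$ and arity $k$ the \emph{degree} $2j-k$. The normalized complex is dual to the span of forests without isolated vertices. So it vanishes in negative degrees, and it is spanned by chord diagrams in degree $0$. The differential $d^n$ is a map $A_j\to A_{j+1}$ of degree $1-d$.

On the set of linear orders of $\{1,\dots,k\}$, let $x_{ij}$ be the function recording whether $j$ precedes $i$. By Varchenko--Gelfand \cite{VG}, the monomials $x_f$ form a basis of all functions, and the graded ring associated to the polynomial degree is $P(k)^*$. Dually, the associative operad $Ass$ has a decreasing filtration with associated graded $P$. The symbol of a product of Lie words is the same word in $P$.

\begin{definition}[The operators $o$ and $w$]
Let $o\colon A_j\to A_{j+1}$ be the connecting map of the filtered cosimplicial module $Ass$. Let $w\colon A_j\to A_j$ be the connecting map of the complex $\bigoplus_\pi P(\pi)\otimes\Lambda(L(\pi))$. Their degrees are $1$ and $-1$.
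\end{definition}

The second complex makes sense because a coface that preserves the weight identifies the corresponding spaces $L(\pi)$.

\subsection{The Euler class formula}

\begin{proposition}\label{prop:Euler}
We have $d^n=\ad_w^{d}(o)$.
\end{proposition}

\begin{proof}
We argue in cohomology. Let $\calP$ be the category of pairs $(k,\pi)$, where a morphism $(k,\pi)\to(k',\pi')$ is a composite of cofaces $\alpha\colon\RR^{k'}\to\RR^k$ such that $\alpha^{-1}(\RR^\pi)\subset\RR^{\pi'}$. Here a coface repeats a coordinate or inserts a zero at either end. Morphisms do not increase the weight.

Let $F(\pi)$ be the space of functions on the set of families of linear orders on the blocks of $\pi$. It has the basis $x_f$, where the partition $\pi_f$ of $f$ refines $\pi$. For a functor $T$ from $\calP$ to complexes, the coend over partitions is therefore
\[B_k(T):=\int^\pi T(k,\pi)\otimes F(\pi)=\bigoplus_fT(k,\pi_f).\]
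Restriction of functions makes $B(T)$ a semisimplicial complex, which is exact in $T$. For the constant functor, $B(\KK)=Ass^*$. Let $\KK_j$ be the functor equal to $\KK$ in weight $j$ and to $0$ elsewhere. Then $B(\KK_j)$ computes $A_j^*$.

Let $T_d(k,\pi)$ be the complex of cochains on $\RR^k\otimes\RR^d$ with support in $\RR^\pi\otimes\RR^d$. We use singular cochains modulo those with empty support. We claim that $B(T_d)$ is a model for the cochains of $\calK_n$. Set
\[X(k)=\{(v,\theta)\in(\RR^d)^k\times\calK_n(k)\ :\ \langle v_i-v_j,\theta_{ij}\rangle>0\text{ whenever $\theta_{ij}$ is horizontal}\}.\]
These sets are open and stable under the cofaces. Their fibres over $\calK_n(k)$ are convex. They are nonempty, since one can take for $v$ the horizontal coordinates of a nearby configuration. So $X\to\calK_n$ is a weak equivalence. Where $v_i=v_j$, the vertical component of $\theta_{ij}$ is nonzero. Hence $F(\pi)$ consists of locally constant functions on the part of $X(k)$ lying over $\RR^\pi\otimes\RR^d$. Multiplication gives a semisimplicial map $B(T_d)\to C^*(X)$. It sends the product of the Thom class of $\pi_f$ with $x_f$ to $\omega_f$: this is clear for $k=2$ and follows in general by taking products. This proves the claim.

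The cohomology of $T_d$ in weight $j$ is $\KK$ in degree $dj$. So filtering $T_d$ by weight gives the Postnikov filtration in each arity, and $d^n$ is the connecting map between weights $j+1$ and $j$. Let $\mathcal I$ be the category of arrows of $\calP$ from weight $j+1$ to weight $j$, with source and target functors $s,t$. The two layers of $T_d$ are glued by a transformation $s^*T_d\to t^*T_d$, that is by a class
\[\chi_d\in H^d(\mathcal I)=\operatorname{Ext}_{\calP}^{d+1}(\KK_{j+1},\KK_j),\]
and $d^n$ is the action of this class on $B$. By construction, the Thom class of $s^*L\otimes\RR^d$ restricts to $\chi_d$ times that of $t^*L\otimes\RR^d$. Thus $\chi_d=\chi_1^d$, and $\chi_0=1$ acts as $o$.

To find $\chi_1$, let $\mathbb Z/2$ act on $\RR$ by the sign. The equivariant class is $\chi=\chi_1+u$, where $u$ generates $H^1(B\mathbb Z/2)$, because each single arrow induces a linear injection of corank one up to homotopy. Applying $Sq^1$ to the relation between Thom classes gives
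\[\chi^2=\chi\,(s^*w_1(L)+t^*w_1(L)+u).\]
Since $\chi$ is not a zero divisor, $\chi_1=s^*w_1(L)+t^*w_1(L)$. These two summands act by composition with $w$ on the two sides.
\end{proof}

\section{Graph models}

We now represent $A$, $w$ and $o$ on a graph complex, and we introduce the weight which will detect $d^n$.

\subsection{Graph complexes}
A \emph{graph} has internal vertices of valence at least $3$, external vertices of valence at least $1$ placed in order on an oriented line, edges, and legs labelled by a finite set $S$. Its \emph{degree} is the total excess of the valences over these minima. A \emph{contraction} $\Gamma/e$ collapses either a non-loop edge with at least one internal end, or the segment between two consecutive external vertices. Contractions preserve
\[L(\Gamma):=H_1(\Gamma,\ \text{external vertices and ends of legs};\ \RR).\]
A graph is \emph{rooted} if every component contains an external vertex. It is \emph{admissible} if it is rooted and simple, and no vertex carries two legs.

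\begin{definition}[Graph complex]
A \emph{coefficient system} $\sfC$ assigns a complex to each graph, contravariantly for isomorphisms and contractions. We set
\[G_S(\sfC)=\bigoplus_{[\Gamma]\text{ admissible}}\sfC(\Gamma)^{\Aut\Gamma},\qquad(\delta c)(\Gamma)=d_{\sfC}\,c(\Gamma)+\sum_ec(\Gamma/e),\]
where $c$ vanishes on graphs that are not admissible. We write $G_S=G_S(\KK)$ and $G=G_\emptyset$.
\end{definition}

So the elements of $G_S$ are finitely supported functions on graphs, and $\delta$ splits vertices. We identify a graph with its indicator function. Operations such as the gluing $\circ$ of legs are extended to functions in the same way as splitting: the value on a graph is the sum over all ways of exhibiting it as a result of the operation.

Let $G_S^{\rm odd}\subset G_S^+\subset G_S$ be spanned respectively by the graphs whose automorphism group has odd order and by the graphs whose automorphisms preserve the orientation of $L(\Gamma)$. They are subcomplexes: the first is spanned by the sums over all labellings of internal vertices, and the second is the image of $G_S(\Lambda(L))$.

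\begin{lemma}\label{lem:Rigid}\leavevmode
\begin{enumerate}
\item The inclusions $G_S^{\rm odd}\subset G_S^+\subset G_S$ are quasi-isomorphisms. So $w$ acts on $H(G_S)$.
\item The normalized complex of $P$, viewed as functions on graphs without internal vertices, embeds quasi-isomorphically in $G$, compatibly with $w$.
\item Let $\sfC\to\sfC'$ be a quasi-isomorphism of bounded coefficient systems. Assume that, for both, the map $\sfC(\Gamma/e)^{\Aut\Gamma}\to\sfC(\Gamma)^{\Aut\Gamma}$ is a quasi-isomorphism whenever $e$ joins an external to an internal vertex and is fixed by $\Aut\Gamma$. Then $G_S(\sfC)\to G_S(\sfC')$ is a quasi-isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Allow isolated external vertices and add the two outer cofaces. The original complexes are direct summands of the new ones, as in the normalization of a cosimplicial module. For fixed degree and fixed $\dim L$, only finitely many arities occur. So we may fix the arity and ignore the cofaces.

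Call a half-edge at an external vertex \emph{lower} unless it leads to a later external vertex. Call an external vertex \emph{bad} if it has at least two lower half-edges, or exactly one and this one leads to an internal vertex. Graphs without bad vertices have no internal vertices and no automorphisms. For $S=\emptyset$, they are the increasing forests.

In any other graph, let $a$ be the last bad vertex. Contractions never move it later. Filter first by the position of $a$, then by the number of internal vertices, not counting the internal neighbour of $a$ when $a$ has a single lower half-edge. In the associated graded, the only remaining contraction is that of this edge. It is a bijection from the graphs in which $a$ has one lower half-edge to those in which it has several, and it preserves automorphism groups and their action on $L$. In all the cases of the statement, restriction to the graphs without bad vertices is therefore a quasi-isomorphism. This proves the three claims. The map in (2) is a chain map by Arnold's relations, and it lifts to $\Lambda$ because $L(\Gamma)=L(\pi)^*$ for a forest with partition $\pi$.
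\end{proof}

\subsection{Ribbon graphs and weights}
A \emph{ribbon structure} consists of a cyclic order of the half-edges at each internal vertex and a linear order at each external vertex. Let $R_S$ be the complex of functions on rooted ribbon graphs, not necessarily simple, and let $R=R_\emptyset$. We also use ribbon graphs in which each component merely contains a leg. All these graphs have no automorphisms, so $w$ acts on their complexes. Summing over ribbon structures defines a chain map $G_S\to R_S$ compatible with $w$ and with gluing, which we leave implicit.

The thickening of a ribbon graph has $b$ closed faces, and boundary arcs which join the legs and the ends of the line. The arcs define a permutation $\sigma$ of $S\sqcup\{*\}$. For $S=\emptyset$, the single arc is called the \emph{root face}. In degree $0$, we set
\[W(\Gamma)=N^b\sigma,\qquad W'(\Gamma)=bN^{b-1}\sigma,\]
and we set both to zero in positive degrees. These $\KK$-linear maps vanish on boundaries, since a ribbon graph of degree $1$ has two splittings, with the same faces. The map $W$ is the weight system of $\End(V)$, where $V$ has formal dimension $N$ and labels the line \cite{BN}. It turns gluing into contraction of tensors.

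\begin{proposition}\label{prop:Plane}
On classes of degree $0$ in $A$, we have $W\circ\ad_w(o)=N^2W'$.
\end{proposition}

\begin{proof}
Let $D$ be a chord diagram with $b$ closed faces. As $wD=0$, we must show that $W(woD)=bN^{b+1}$. Number the chords, and lift $D$ to the product of commutators in this order. For an arc $\alpha$ of the line, let $p(\alpha)$ and $q(\alpha)$ be the chords at its start and end, with the values $0$ and $\infty$ at the ends of the line. The Leibniz rule shows that the coboundary of the lift is the sum, over $\alpha$, of a new letter $y_\alpha$ placed just after the factor $p(\alpha)$ or just before the factor $q(\alpha)$. Hence $oD$ is the sum of the terms in which a chord $c$ is replaced by $[y_\alpha,c]$, with coefficient
\[m(\alpha,c)=\mathbf 1_{c>p(\alpha)}+\mathbf 1_{c\ge q(\alpha)}.\]

Let $\beta^+$ be the arc following $\beta$ on its face, and let $D_{\alpha\beta}$ be $D$ with a new chord between the arcs $\alpha$ and $\beta$. In $R$, the cycle $oD$ is the sum of the paths from $D_{\alpha\beta}$ to $D_{\alpha\beta^+}$, which slide one end of the new chord along $q(\beta)$, with coefficients $m(\alpha,q(\beta))$. For $\alpha\ne\beta$, the number of path ends at $D_{\alpha\beta}$ is $\mathbf 1_{q(\alpha)=q(\beta)}+\mathbf 1_{p(\alpha)=p(\beta)}$ modulo $2$. For $\alpha=\beta$, it is even. So the paths close up through one identification $D_{\alpha\beta}\cong D_{\alpha^+\beta^+}$ for each chord $c$, where $\alpha,\beta$ are the two arcs ending at $c$. Both diagrams are $D$ with $c$ doubled, and the identification exchanges the old and the new chord.

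List the arcs face by face, following each face from some starting arc, and the root face from its beginning. Orient $L(D_{\alpha\beta})$ by an orientation of $L(D)$ and by directing the new chord from its earlier to its later end. Then $woD$ is the sum of the diagrams at which a slide or an identification reverses this orientation. A slide does so exactly when $\alpha$ and $\beta$ lie on the same closed face and $\beta$ is its last arc. An identification does so exactly when $\alpha$ and $\beta$ lie on the same closed face and one of them is its last arc. In both cases the new chord divides a face, so the weight is $N^{b+1}$.

Fix a closed face, and let $c$ be the chord at the end of its last arc. The sum of $m(\alpha,c)$ over the face telescopes to the number of times the face runs along $c$. If this number is $1$, no identification contributes. If it is $2$, exactly one does. So each closed face contributes $N^{b+1}$.
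\end{proof}

For a single chord we get $N^2$, in agreement with the obstruction computed in \cite{Sa}.

\subsection{The operator $o$ on graphs}

\begin{lemma}\label{lem:Tour}
Take a cycle in $G^{\rm odd}$, and order the vertices of each of its graphs, extending the order of the external ones. Its image under $o$ is represented by the sum of the admissible terms of the following four types.
\begin{enumerate}
\item[\rm(T1)] A new edge from a vertex $c$ to the midpoint of an edge, when $c$ lies strictly between the ends of this edge in the order.
\item[\rm(T2)] A new edge from a vertex $c$ to a new point on an arc of the line, when $c$ lies strictly between the ends of this arc. The two outer arcs extend to $\pm\infty$.
\item[\rm(T3)] A splitting of a vertex in which one edge is doubled and attached to both new vertices.
\item[\rm(T4)] Reordering terms. The ordinary splittings inherit orders and cancel after reordering. Exchanging two consecutive vertices $a,b$ contributes the graph with a new edge $ab$.
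\end{enumerate}
\end{lemma}

\begin{proof}
Tournaments form an operad under substitution, and it contains the operad of linear orders. Let $1+\partial_{ab}$ reverse the arrow between $a$ and $b$. The span of the tournaments on a set is free of rank one over $\KK[\partial_{ab}]/(\partial_{ab}^2)$. Filtering by the degree in the $\partial_{ab}$ gives the span of simple graphs, and induces the above filtration on $Ass$.

Consider the combinations of tournaments on $k$ external and $l$ internal vertices which are invariant under relabelling the internal ones. They form a complex by twisting. The differential is the sum of the cofaces, of the substitutions of the commutator of $Ass$ into a vertex, creating one more internal vertex, and of the commutator with a new internal vertex. When an internal vertex is split, one sums over unordered pairs of labels for the two new vertices. The square vanishes by associativity and by the Leibniz and Jacobi identities, and $Ass$ is a subcomplex in $l=0$. Filter by the degree in the $\partial_{ab}$ minus $l$.

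The associated graded maps to $G$ by restriction to admissible graphs. It also contains $G^{\rm odd}$: an ordered graph lifts to $\prod_e\partial_e$ applied to its order, summed over labellings. By Lemma~\ref{lem:Rigid}, we can compute $o$ from the differential of such a lift.

Splitting $v$ into $v',v''$ replaces $\partial_{vb}$ by $\partial_{v'b}+\partial_{v''b}+\partial_{v'b}\partial_{v''b}$. The quadratic term gives (T3). The terms creating a bivalent internal vertex on an edge come in pairs which differ by the position of this vertex in the order, and the difference is (T1). In the same way, the terms creating an isolated external vertex give (T2). Those creating a univalent internal vertex pair off with the outer commutator. In their difference this vertex is at most bivalent, so it is discarded. The remaining terms give (T4).
\end{proof}

\section{Localization}

This section reduces the problem to the existence of highly symmetric graph cycles with nonzero weight.

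\subsection{Equivariant classes}
Let $C_2=\{1,\iota\}$, and let $\sfE$ be the algebra of normalized cochains on $EC_2$. It is free of rank one over $\KK[C_2]$ in each degree, and $\sfE/\sfE^{>M}$ consists of the cochains on $S^M$. For a $C_2$-complex $X$ and $0\le M\le\infty$, set
\[\HH_M(X)=H\big((X\otimes\sfE/\sfE^{>M})^{C_2}\big).\]
It is a module over $\HH_M(\KK)=\KK[u]/(u^{M+1})$. We write $\kappa_0\in H(X)$ for the class underlying $\kappa\in\HH_M(X)$. For finite $M$, the functor $\HH_M$ preserves quasi-isomorphisms. For $M\ge2$, the class $u$ annihilates $\HH_M(X\otimes\KK[C_2])$. If the action is trivial, a class of degree $0$ is a sum $\sum_mz_mu^m$ with $z_m\in H_m(X)$.

\subsection{The test graph}
Let $Y_1$ be the square with legs $1,2,3,4$ in cyclic order. Let $Y_2$ be the trivalent tree with legs $1,2$ at one vertex and $3,4$ at the other. Both have an involution $\iota$ inducing $(13)(24)$. Attach to each leg a new trivalent vertex, called a \emph{fork}. This gives graphs $H_1,H_2$ with eight legs, to which we extend $\iota$. It fixes no vertex, and it preserves the orientation of $L$ for all four graphs. Set
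\[Y=Y_1+NY_2,\qquad H=H_1+NH_2 .\]
Let $\iota$ act on $G_8$, $R_8$ and $R_4$ by relabelling the legs. Gluing along $S$ identifies $\det L(\Gamma\circ\Gamma')\otimes\det\RR^S$ with $\det L(\Gamma)\otimes\det L(\Gamma')$, and $\iota$ is an even permutation of the legs. So our gluing maps are equivariant and $\Lambda$-bilinear. In particular, $w(\kappa\circ H)=(w\kappa)\circ H$.

Write $\langle ij\cdots\rangle$ for the tensor $\tr(x_ix_j\cdots)$. Listing the ribbon structures gives
\begin{align*}
W(Y_1)&=N(\langle1234\rangle+\langle4321\rangle)+\textstyle\sum_i\langle i\rangle(\langle jkl\rangle+\langle lkj\rangle),\\
W(Y_2)&=\langle1234\rangle+\langle4321\rangle+(1+\iota)\langle2134\rangle ,
\end{align*}
where $\{i,j,k,l\}=\{1,2,3,4\}$. Therefore
\begin{equation}\label{eq:norm}
W(Y)\equiv0\quad\text{and}\quad W'(Y)\equiv W(Y_2)\qquad\text{modulo the image of }1+\iota .
\end{equation}

For vertices $a,b,c$ and edges or legs $e,e'$ of $H_i$, let $[a,b]$, $[c,e]$ and $[e,e']$ denote $H_i$ with a new edge between the given vertices or midpoints. Non-simple graphs count as zero. Let $[c,*]$ and $[e,*]$ denote $H_i$ with a new edge to a new external vertex. When we glue, this vertex goes to the end of the line.

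Choose an order on the vertices of $H_i$, and regard the legs as coming from $-\infty$. Set
\[y^0=\sum_{c\text{ between the ends of }e}[c,e]+\sum_c[c,*]+\sum_{(v,c)\text{ adjacent}}[c,e_{v,c}],\]
where $e_{v,c}$ is either of the two edges or legs at $v$ other than $vc$. The two choices give isomorphic graphs. We use the chosen order at one vertex of $EC_2$ and its image under $\iota$ at the other, so that $y^0$ has coefficients in $\sfE^0$. Let $y^1$, with coefficients in $\sfE^1$, be the sum of the $[a,b]$ over the pairs on which the two orders differ. Let $y$ be $y^0+y^1$ for $H_1$ plus $N$ times $y^0+y^1$ for $H_2$.

\begin{lemma}\label{lem:Curv}
The total differential of $y$ is $\sum_{\{s,s'\}}[s,s']+\sum_s[s,*]$, where $s\ne s'$ run over the legs. So it equals $\gamma\circ Y$, where $\gamma$ is a sum of graphs made of the four forks and one more edge. The same formula holds for every simple trivalent graph $Y$ with four legs.
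\end{lemma}

\begin{proof}
We have $\delta[c,e]=\sum_{e'\ni c}[e',e]$, and likewise for $[c,*]$. So the second sum in $y^0$ gives $\sum_s[s,*]$. In the differential of the first sum, a term $[e,e']$ with $e,e'$ disjoint occurs an even number of times, unless both are legs, in which case it occurs once. If $e,e'$ meet at $v$, then $[e,e']$ is the graph $\Delta_v$ in which $v$ is replaced by a triangle. It occurs when their other ends lie on the same side of $v$ and they are not both legs. Hence $\Delta_v$ occurs an odd number of times if and only if $v$ is not a fork.

The third sum contributes $\Delta_v$ once for each neighbour of $v$, which is an odd number of times. Its other terms cancel between $(v,c)$ and $(c,v)$. Indeed, if $e,\bar e$ and $e',\bar e'$ are the other edges at $v$ and at $c$, then $[e,\bar e']\cong[\bar e,e']$. There remains $\Delta_v=[s,s']$ for each fork $v$ with legs $s,s'$. Finally, exchanging two consecutive vertices $a,b$ changes $y^0$ by $\delta[a,b]$, and $y^1$ is a cocycle for the differential of $\sfE$.
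\end{proof}

Let $\mathcal Y$ be the complex spanned by the ribbon structures on the graphs $[a,b]$, $[c,e]$, $[c,*]$ and on their iterated splittings. Let $\mathcal E$ be spanned by the ribbon structures on the graphs occurring in $\gamma$. Consider the mapping cones
\[Q'=\operatorname{cone}(\mathcal E\xrightarrow{\circ Y}\mathcal Y),\qquad Q=\operatorname{cone}(R_4\xrightarrow{\circ Y}R).\]
By Lemma~\ref{lem:Curv}, the pair $(y,\gamma)$ defines a class $\zeta\in\HH_\infty(Q')$. Gluing gives a pairing $R_8\otimes Q'\to Q$.

\begin{lemma}\label{lem:Glue}
For finite $M$ and any $\kappa\in\HH_M(G_8)$, the image of $\ad_w^d(o)(\kappa\circ H)$ in $\HH_M(Q)$ is $\kappa\circ w^d\zeta$.
\end{lemma}

\begin{proof}
First let $d=0$. Represent $\kappa$ in $G_8^{\rm odd}$, choose orders on its graphs equivariantly, and place the vertices of $H_i$ last, in the orders used for $y$. Lemma~\ref{lem:Tour} applies with coefficients in $\sfE$, whose differential contributes to (T4). Consider the terms (T1) and (T2) with $c\in H_i$, the terms (T3) which double an edge inside $H_i$, and the terms (T4) which reorder $H_i$. They add up to $\kappa\circ y$. Every other term leaves $Y_i$ untouched and does not depend on it. So $o(\kappa\circ H)$ is represented by a cycle
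\[a\circ Y+\kappa\circ y ,\]
where the four-legged chain $a$ is independent of $Y$.

By Lemma~\ref{lem:Curv}, it follows that $(\delta a+\kappa\circ\gamma)\circ Y=0$. This identity holds, with the same $a$, for every simple trivalent $Y$ without automorphisms. Take a union of four distinct, sufficiently large, bridgeless graphs with one leg each. Gluing it is injective on the finitely many graphs involved, so $\delta a=\kappa\circ\gamma$. Hence our cycle is homologous in $Q$ to $(\kappa\circ y,\kappa\circ\gamma)=\kappa\circ\zeta$.

The general case follows by induction on $d$, from $w(\kappa\circ H)=w\kappa\circ H$ and the Leibniz rule.
\end{proof}

\begin{lemma}\label{lem:Local}
There is an integer $\nu\ge1$ such that $u^\nu w^3\zeta=u^{\nu+2}w\zeta$.
\end{lemma}

\begin{proof}
Invert $u$, and filter $Q'$ by degree. A pair of ribbon graphs exchanged by $\iota$ contributes nothing. On an invariant ribbon graph, $w$ acts by $0$ or by $u$, according to whether $\iota$ preserves or reverses the orientation of $L$. So $w(w+u)$ vanishes on the homology of the subcomplex $\mathcal Y_0$ of graphs of degree $0$. It suffices to show that $w=u$ for
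\[Q'/\mathcal Y_0=\mathcal E[1]\oplus\mathcal Y/\mathcal Y_0,\]
since this gives $w(w+u)^2\zeta=0$.

No graph of degree $1$ is invariant. An automorphism inducing $\iota$ on the legs would fix the unique $4$-valent vertex $c$. For $[c,*]$, it would restrict to $\iota$ on $H_i$, which fixes no vertex. For $[c,e]$, the edge $e$ cannot be a leg, as otherwise one pair of twin legs would be separated and its image would not. So the automorphism permutes the forks as $\iota$ does, and $c$ is a vertex of $Y_i$. Then $c$ is adjacent to some fork $f$ but not to $\iota f$, a contradiction.

In degree $2$, an automorphism of $[a,b]$ preserves the new edge, so the invariant graphs are the $[a,\iota a]$. In $\mathcal E$, they are the forks with a new edge between two legs $s$ and $\iota s$. In both cases the new edge adds one dimension to $L$ and is flipped, so the orientation is reversed.
\end{proof}

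\begin{proposition}\label{prop:Reduce}
Let $d$ be odd, let $d+\nu\le M<\infty$, and let $\kappa\in\HH_M(G_8)$ have degree $0$. Write $\kappa\circ H=\sum_mz_mu^m$, with $z_m\in A$ of degree $m$. Then
\[W\big(\ad_w^d(o)\,z_{d-1}\big)=N^2\,W(\kappa_0\circ H_2).\]
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:Glue} and~\ref{lem:Local}, the class $u^\nu(\ad_w^d(o)+u^{d-1}\ad_w(o))(\kappa\circ H)$ vanishes in $\HH_M(Q)$. By \eqref{eq:norm}, the composite of $\circ Y\colon R_4\to R$ with $W$ factors equivariantly through $R_4\otimes\KK[C_2]$. So $W$ extends to a map from $Q$ to $Q''=\operatorname{cone}(R_4\otimes\KK[C_2]\to\KK)$, and $u$ annihilates the kernel of $\HH_M(\KK)\to\HH_M(Q'')$. As $W$ is concentrated in degree $0$, we obtain
\[u^{\nu+d}\,\big(W(\ad_w^d(o)z_{d-1})+W(\ad_w(o)z_0)\big)=0\quad\text{in }\KK[u]/(u^{M+1}).\]
The two weights are therefore equal. By Proposition~\ref{prop:Plane}, the second one is $N^2W'(\kappa_0\circ H)$.

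The closed faces of $\kappa_0\circ H$ either lie inside $Y$ or do not. Accordingly $W'(\kappa_0\circ H)=\phi(W'Y)+\phi'(WY)$, where $\phi$ and $\phi'$ are the values of $W$ and $W'$ on $\kappa_0$ glued, through the forks, to a permutation of the four legs. Both functionals are $\iota$-invariant, since $\kappa_0$ is. By \eqref{eq:norm}, the sum equals $\phi(WY_2)=W(\kappa_0\circ H_2)$.
\end{proof}

\section{Symmetric backgrounds}

The goal of this section is the following result.

\begin{proposition}\label{prop:Back}
For every finite $M$, there is a class $\kappa\in\HH_M(G_8)$ of degree $0$ such that $W(\kappa_0\circ H_2)\ne0$.
\end{proposition}

We first construct it for graphs with an auxiliary decoration, and then remove the decoration.

\subsection{Flows and central diagrams}
A \emph{flow} on $\Gamma$ is an element $q$ of the mod $2$ version $L(\Gamma;\FF_2)$ of $L(\Gamma)$. It is a set of \emph{heavy} edges and legs, of even valence at each internal vertex. The others are \emph{light}. Until \S\ref{subsec:Hair}, all legs and all edges at external vertices are light.

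We define a weight $W^\flat$ for graphs with a flow. Sum over the ribbon structures and over the colourings of the faces by $V_0$ and $V_1$ such that the heavy edges are those separating different colours. Give $V_0$ and $V_1$ the formal dimensions $N$ and $0$, and colour the line by $V_1$. A light leg then carries $\h=\End(V_0)\oplus\End(V_1)$. For a rooted graph without legs, $W^\flat$ is the sum of $N^b$ over those ribbon structures whose root face represents $q$.

Let $\tau$ be the heavy square with legs at two opposite vertices and a light diagonal between the other two. A coloured ribbon structure on it amounts to an orientation of the square and a colour for each leg and for the diagonal. The automorphism of $\tau$ reverses the square, so each colouring is counted once. Taking traces in $V_0\otimes V_1^*$ gives
\begin{equation}\label{eq:tau}
W^\flat(\tau)=N^2\Pi+N(\id_1\tr_1+\id_1\tr_0+\id_0\tr_1)\in\End(\h),
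\end{equation}
where $\Pi$ is the projection onto $\End(V_1)$, and $\id_a$ and $\tr_a$ refer to $V_a$.

Let $J$ be a combination of trivalent graphs with flows and without external vertices. Let $\xi_iJ$ be obtained by attaching a new leg $x$ to the middle of the leg $i$. Attaching $x$ at every vertex of $J$ gives a chain with boundary $\sum_i\xi_iJ$, because each edge is met twice. For $J=\tau$, this says that $\tau$ slides through a light trivalent vertex. So, if $\tau_i$ denotes the gluing of $\tau$ to the leg $i$, we have in homology
\begin{equation}\label{eq:slide}
\textstyle\sum_i\xi_i=0,\qquad\xi_i\tau_j=\tau_j\xi_i,\qquad\tau_i\xi_i=\tau_x\xi_i .
\end{equation}

\begin{definition}[Central diagrams]
For $r\in\{1,3\}$ and $m\ge2$, let $J_{r,m}$ be a heavy polygon with $r$ consecutive legs $i\in I$ followed by $m$ legs $j\in I'$. We set
\[Z_{r,m}=\prod_{i\in I,\,j\in I'}(\tau_i+\tau_j)\prod_{j\in I'}(\tau_j+N^2)\cdot J_{r,m}.\]
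\end{definition}

\begin{lemma}\label{lem:Invariant}
Both $\sum_{i\in I}\xi_iZ_{r,m}$ and $\sum_{j\in I'}\xi_jZ_{r,m}$ are boundaries.
\end{lemma}

\begin{proof}
By \eqref{eq:slide}, the class $\sum_I\xi_iJ_{r,m}=\sum_{I'}\xi_jJ_{r,m}$ is annihilated by $\prod_I(\tau_x+\tau_i)$ and by $\prod_{I'}(\tau_x+\tau_j)$. So it is annihilated by their resultant $\prod(\tau_i+\tau_j)$.
\end{proof}

Let the legs in $I$ act in order on $V_1$, and let those in $I'$ act in order on $\h^{\otimes3}$ through the adjoint action. Let $c_m=\sum E_{a_1a_2}E_{a_2a_3}\cdots E_{a_ma_1}$ be the Gelfand invariants of $\mathfrak{gl}(V_0)$.

\begin{lemma}\label{lem:Gelfand}
Some $\KK$-linear combination $Z_m$ of $Z_{1,m}$ and $Z_{3,m}$ acts, under $W^\flat$, as $\id_{V_1}\otimes c_m$.
\end{lemma}

\begin{proof}
The adjoint action kills $\id_0$ and $\id_1$. By \eqref{eq:tau}, the factor $\tau_j+N^2$ therefore forces the leg $j$ to have colour $V_0$, and $\tau_j$ then acts as zero. On each leg $i\in I$ there remains
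\[\Pi\,W^\flat(\tau)^m=N^{2m}\big(\Pi+\id_1(\epsilon_0\tr_0+\epsilon_1\tr_1)\big),\qquad\epsilon_0,\epsilon_1\in N^{-1}\FF_2[N^{-1}].\]
The $V_0$-side of the polygon carries the legs in $I'$, so no closed face of colour $V_0$ appears. The two orientations of the polygon give $c_m$ and its reverse $c_m^{\rm op}$. Up to a common power of $N$, their coefficients lie in $\FF_2[N^{-1}]$, and the constant terms come from $\Pi$ alone.

For $r=1$, the constant terms are $1$ and $1$. For $r=3$, one orientation creates two closed faces of colour $V_1$ and the other creates none, so they are $0$ and $1$ in some order. The matrix of coefficients is thus invertible.
\end{proof}

\subsection{Frobenius powers}
Consider simple rooted graphs with flows on three lines, numbered $0,1,2$, without legs and without edges between two external vertices. Require that the graph connect line $0$ to at least one of the other lines. Functions on these graphs form a non-unital dg algebra $\calA$ under concatenation. Let $\iota$ exchange lines $1$ and $2$. For $a=1,2$, let $Z_{r,m}^{(a)}\in\calA$ be obtained by attaching the legs in $I$ to line $0$ and those in $I'$ to line $a$, in order and at distinct points. Define $Z^{(a)}_m$ likewise.

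Filter $\calA$ by the excess valence of the external vertices. The steps $F_s$ are subcomplexes, $F_{-1}=0$, and $F_sF_t\subset F_{s+t}$. We give $H(\calA)$ the image filtration.

\begin{lemma}\label{lem:Nilp}
The commutator with any polynomial in the $Z_{r,m}^{(a)}$ sends $F_sH(\calA)$ into $F_{s-1}H(\calA)$.
\end{lemma}

\begin{proof}
By the Leibniz rule, it suffices to treat $Z=Z_{r,m}^{(a)}$. Let $g\in F_s$ be a cycle. We move $Z$ past $g$ on one line at a time, keeping it on a fixed side of $g$ on the other line.

Define $g\{Z\}$ as follows. Replace one external vertex $v$ of $g$ on the given line by the external vertices of $Z$ on that line, distribute the half-edges of $v$ among them, and sum over all choices. By Lemma~\ref{lem:Invariant}, the sum of the $\xi_iZ$ over the legs on this line is a boundary $\delta Z'$. Define $g\{Z'\}$ in the same way, except that one half-edge of $v$ is glued to the leg $x$. Then $g\{Z\}\in F_{s+1}$ and $g\{Z'\}\in F_s$.

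In $\delta(g\{Z\})$, the terms which split off half-edges of $v$ between two consecutive legs of $Z$ cancel in pairs. The terms which split off all the half-edges of $v$ on one side of $Z$ telescope. Their sum is $Z$ placed before $g$ plus $Z$ placed after $g$. Apart from $(\delta g)\{Z\}=0$, there remain the terms in which a leg of $Z$ and $t\ge1$ half-edges of $v$ move to a new internal vertex. They lie in $F_{s+1-t}$, and those with $t=1$ add up to $g\{\delta Z'\}$. Since splitting an external vertex lowers the filtration and $\delta g=0$, this sum is congruent to $\delta(g\{Z'\})$ modulo $F_{s-1}$.
\end{proof}

\begin{lemma}\label{lem:Frob}
Let $p$ be a polynomial without constant term, and let $g=p(Z^{(1)}_2,Z^{(1)}_3,\dots)\,p(Z^{(2)}_2,Z^{(2)}_3,\dots)$. For every finite $M$, some power $g^{2^k}$ underlies a class in $\HH_M(\calA)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Nilp}, the two factors commute in homology, so the class of $g$ is invariant. Moreover, $\ad_g$ is locally nilpotent on $H(\calA)$.

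We use induction on $M$, starting from $\HH_0(\calA)=H(\calA)$. The algebra defining $\HH_{M+1}(\calA)$ is a square-zero extension of the one defining $\HH_M(\calA)$ by a shift of $\calA$. So the obstruction to lifting is a derivation $\partial\colon\HH_M(\calA)\to H(\calA)$. If $\tilde g$ lifts $g^{2^k}$, then in characteristic $2$
\[\partial(\tilde g^{2^l})=\big(\ad_{g^{2^k}}\big)^{2^l-1}(\partial\tilde g)=\ad_g^{2^k(2^l-1)}(\partial\tilde g).\]
This vanishes for large $l$.
\end{proof}

\subsection{Closing the auxiliary lines}
On $\End(V_0)^{\otimes3}$, let $\sigma$ be the cyclic permutation of the factors, and let $\Omega=\sum\ad E_{ab}\otimes\ad E_{ba}\otimes1$.

\begin{lemma}\label{lem:Idem}
There is a polynomial $p$ over $\KK$ such that $p(c_2,c_3,\dots)$ acts on $\End(V_0)^{\otimes s}$ as zero for $0\le s\le2$, and as an idempotent for $s=3$, with $\vartheta:=\tr(p\,\sigma\,\Omega)\ne0$.
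\end{lemma}

\begin{proof}
We lift to the local ring $\mathcal O=\mathbb Z[N]_{(2)}$, whose residue field is $\KK$. Identities between diagrams over $\mathcal O$ can be checked for large integers $N$. The irreducible constituents of $\End(V_0)^{\otimes s}$ are the representations $[\lambda,\mu]$ indexed by pairs of partitions with $|\lambda|=|\mu|\le s$. The Perelomov--Popov formula \cite{PP} reads $1-\sum_{m\ge0}c_mx^{-m-1}=\prod_i(x-l_i-1)/(x-l_i)$, where $l_i$ is the $i$-th entry of the highest weight plus $N-i$. Adding one box at a time, and writing $\mathrm{ct}$ for its content, we find that on $[\lambda,\mu]$ this equals
\[\Big(1-\frac Nx\Big)\prod_{\square\in\lambda}\big(1-(x-N-\mathrm{ct}\,\square)^{-2}\big)\prod_{\square\in\mu}\big(1-(x+\mathrm{ct}\,\square)^{-2}\big)^{-1}.\]
Let $\alpha(\lambda)$ be the number of boxes of even content minus the number of boxes of odd content. Modulo $2$, the expression becomes
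\[\frac{x+N}{x}\Big(\frac{x+N+1}{x+N}\Big)^{2\alpha(\lambda)}\Big(\frac{x+1}{x}\Big)^{-2\alpha(\mu)},\]
which determines $\alpha(\lambda)$ and $\alpha(\mu)$. In sizes at most $3$, the pair $(-1,1)$ occurs exactly for $[21,3]$ and $[21,111]$. By the Chinese remainder theorem, some polynomial $p$ over $\mathcal O$ takes the value $1$ on these two representations and $0$ on all the others.

These two constituents occur only in the traceless tensors, where $\Omega$ acts as the transposition $(12)$ on $V_0^{\otimes3}$ plus the same transposition on $V_0^{*\otimes3}$. The character table of $\mathbb S_3$ gives
\[\tr(p\,\sigma\,\Omega)=\dim[21,111]-\dim[21,3].\]
We have $\dim[\lambda,\mu]=\dim S_\lambda V_0\cdot\dim S_\mu V_0+O(N^4)$. So this trace is a polynomial with leading term $-N^5/3$. It lies in $\mathcal O$, and it is nonzero modulo $2$.
\end{proof}

Take a circle with three marked segments, and put vertices $v,v'$ in two of the three gaps. Take a second copy, and join $v$ and $v'$ to their copies by edges. In each copy, replace $v$ by a triangle, and then replace by a triangle each of the two new vertices lying on the circle. The third vertex of the first triangle, its copy, and their four other neighbours form a copy of $H_2$. Deleting it leaves a connected light graph $\Xi$, with eight legs at distinct vertices and an involution inducing $\iota$.

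Let $\mathsf{Fl}(\Gamma)$ be spanned by the flows on $\Gamma$. We define an equivariant map
\[\Phi\colon\calA\to G_8(\mathsf{Fl})\]
by distributing the vertices of line $a=1,2$ among the three segments of the $a$-th half of $\Xi$, in all ways that preserve their order on each segment. These vertices become internal, and the resulting graphs are admissible. It is a chain map. The splittings of a vertex on a segment correspond to the splittings of the former external vertex, and the terms in which two parts of one vertex go to different segments cancel in pairs.

Choose $p$ as in Lemma~\ref{lem:Idem}, and let $\kappa^\flat\in\HH_M(G_8(\mathsf{Fl}))$ be the image of the class given by Lemma~\ref{lem:Frob}. By Lemma~\ref{lem:Gelfand}, the weight of $\kappa_0^\flat\circ H_2$ is computed by inserting the idempotent $p$ in each circle. Each of the six triangles contributes a factor $N$. Each circle, with its two outgoing edges, is an invariant endomorphism of $\End(V_0)$ which kills the identity and has trace $\vartheta$. So it is $\vartheta/(N^2-1)$ times the projection onto the traceless part, and
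\begin{equation}\label{eq:flat}
W^\flat(\kappa^\flat_0\circ H_2)=\frac{N^6\vartheta^2}{N^2-1}\ne0 .
\end{equation}

\subsection{Removing the flows}\label{subsec:Hair}

\begin{proof}[Proof of Proposition~\ref{prop:Back}]
Let $\mathsf{Pol}(\Gamma)$ be the symmetric algebra over $\KK$ on the dual of $L(\Gamma;\FF_2)$. For a flow $q$, set
\[f_q=\prod_{\ell\in L(\Gamma;\FF_2)^*}\big(1+\ell(q)+\ell\big).\]
This polynomial takes the value $1$ at $q$ and $0$ at every other flow. It defines a map of coefficient systems $\mathsf{Fl}\to\mathsf{Pol}$.

Let $\mathsf{Hair}(\Gamma)$ be the Koszul complex with a polynomial variable $\lambda_e$ for each edge or leg, an exterior variable $\mu_v$ for each internal vertex, and $d\mu_v=\sum_{e\ni v}\lambda_e$. Splitting $v$ sends $\mu_v$ to $\mu_{v'}+\mu_{v''}$. As $\Gamma$ is rooted, the forms $d\mu_v$ are independent, so $\mathsf{Hair}\to\mathsf{Pol}$ is a quasi-isomorphism. For an edge as in Lemma~\ref{lem:Rigid}(3), with internal end $v$, the complex $\mathsf{Hair}(\Gamma)$ is the tensor product of $\mathsf{Hair}(\Gamma/e)$ with the Koszul complex on the invariant variables $\mu_v$ and $d\mu_v$. So that lemma applies, and the image of $\kappa^\flat$ lifts to $\HH_M(G_8(\mathsf{Hair}))$.

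A monomial describes a graph with unlabelled extra legs, called hairs: one on $e$ for each factor $\lambda_e$, at distinct points, and one at $v$ for each factor $\mu_v$. The differential of $G_8(\mathsf{Hair})$ is the splitting of vertices of these hairy graphs.

It remains to attach the hairs to the line. Every permutation of $\{1,\dots,h,*\}$ is the weight of a chord diagram with $h$ legs on the line, since a chord spanning a segment takes its trace. The element $\sum_\sigma N^{\#\text{cycles}(\sigma)}\sigma$ of $\KK[\mathbb S_{h+1}]$ is invertible, as its leading term in $N$ is the identity. So some combination $D_h$ of these diagrams pairs to $1$ with one fixed $(h+1)$-cycle and to $0$ with every other permutation. Append $D_h$ to each graph with $h$ hairs, and glue its legs to the hairs in all ways. This is an equivariant chain map $G_8(\mathsf{Hair})\to G_8$. Let $\kappa$ be the resulting class.

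After summing over the gluings, a ribbon structure keeps its weight $N^b$ if all the hairs lie on the root face, and contributes zero otherwise. A hair on $e$ can lie on either side of $e$. So $\lambda_e$ is evaluated at the number of sides of $e$ on the root face, and $f_q$ selects the ribbon structures whose root face represents $q$ outside $H_2$. As $H_2$ is a tree with light legs, the root face then represents the zero flow on $H_2$. Hence $W(\kappa_0\circ H_2)=W^\flat(\kappa_0^\flat\circ H_2)$, which is nonzero by \eqref{eq:flat}.
\end{proof}

\section{Non-collapse and non-formality}

We can now prove the three theorems of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:Sinha}]
By Propositions~\ref{prop:Reduce} and~\ref{prop:Back}, we have $\ad_w^d(o)\ne0$ for every odd $d$. If $\ad_w^d(o)$ vanished for an even $d$, so would $\ad_w^{d+1}(o)$. So $d^n\ne0$ over $\KK$ for every $n\ge2$, by Proposition~\ref{prop:Euler}. The same holds over $\FF_2$ and over any of its extensions.
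\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Formal}]
We use the model structure on planar dg operads \cite{Mu}, and we discard arity $0$. Formality provides a cofibrant planar operad $O$, a surjective quasi-isomorphism $O\to C_*(\calK_n)$, and a quasi-isomorphism $O\to H_*(\calK_n)$. All the components are cofibrant complexes, so this diagram survives any change of rings. We may thus assume that $R$ is a field of characteristic $2$.

A morphism $\mu=(\mu_2,\mu_3,\dots)$ from $A_\infty$ to a planar dg operad $O$ gives a complex $\prod_kO(k)[-k]$, with differential $d+[\mu,-]$, filtered by arity. For the vertical multiplication of $C_*(\calK_n)$, its spectral sequence is Sinha's in positive weights. Lift this multiplication to $O$ and push it to $H_*(\calK_n)$. The spectral sequence does not change from the first page on.

In $H_*(\calK_n)$, the element $\mu_2$ is a nonzero multiple of the product. Let $\mu_k$ be the first nonzero higher operation. It is a Hochschild cocycle of weight $j$, where $k=j(n-1)+2>2j$. Since $A$ vanishes in negative degrees, $\mu_k=[\mu_2,f]$ for some $f$ of arity $k-1$, and the $\infty$-isotopy $\id+f$ removes it. The successive isotopies converge, and conjugation by their composite is a filtered isomorphism onto the complex with differential $[\mu_2,-]$. So the spectral sequence collapses at the second page, which contradicts Theorem~\ref{thm:Sinha}.
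\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Vassiliev}]
We use two known results, with coefficients in $\FF_2$ and $n\ge4$. First, Sinha's spectral sequence converges to the homology of $\Emb_n\times\Omega^2S^{n-1}$ \cite{Si}. Second, its second page is isomorphic, with respect to the total degree, to $E^1_{\rm Vas}\otimes H_*(\Omega^2S^{n-1})$, where $E^1_{\rm Vas}$ is Vassiliev's first page \cite{Tu1,Tu2}; see also the introduction of \cite{LTV}. All these spaces are finite dimensional in each total degree. If Vassiliev's spectral sequence collapsed, Sinha's second page would have the same dimensions as its limit. This contradicts Theorem~\ref{thm:Sinha}. A stable splitting of the filtration would imply this collapse.
\end{proof}

\begin{further}
Our argument is specific to the prime $2$. It does not decide planar formality in odd characteristic for $n\ge3$, and it says nothing about the integration of integral weight systems to invariants of classical knots. The classes that we construct have very large arity, and the smallest arity in which $d^n$ is nonzero is unknown for $n\ge4$.
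\end{further}

\begin{thebibliography}{LTV}
\bibitem[BN]{BN} D. Bar-Natan, \emph{On the Vassiliev knot invariants}, Topology 34 (1995).
\bibitem[BH]{BH} P. Boavida de Brito and G. Horel, \emph{On the formality of the little disks operad in positive characteristic}, arXiv:1903.09191.
\bibitem[CH]{CH} J. Cirici and G. Horel, \emph{\'Etale cohomology, purity and formality with torsion coefficients}, J. Topol. 15 (2022).
\bibitem[DV]{DV} M. Dehling and B. Vallette, \emph{Symmetric homotopy theory for operads}, Algebr. Geom. Topol. 21 (2021).
\bibitem[GK]{GK} S. Garoufalidis and A. Kricker, \emph{A rational noncommutative invariant of boundary links}, Geom. Topol. 8 (2004).
\bibitem[Ko]{Ko} M. Kontsevich, \emph{Operads and motives in deformation quantization}, Lett. Math. Phys. 48 (1999).
\bibitem[LTV]{LTV} P. Lambrechts, V. Turchin and I. Voli\'c, \emph{The rational homology of spaces of long knots in codimension $>2$}, Geom. Topol. 14 (2010).
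\bibitem[LV]{LV} P. Lambrechts and I. Voli\'c, \emph{Formality of the little $N$-disks operad}, Mem. Amer. Math. Soc. 230 (2014).
\bibitem[MS]{MS} A. Marino and P. Salvatore, \emph{Non collapse of the Sinha spectral sequence for knots in $\RR^3$}, arXiv:2504.16785.
\bibitem[Mo]{Mo} S. Moriya, \emph{Sinha's spectral sequence for long knots in codimension one and non-formality of the little 2-disks operad}, arXiv:2303.08111.
\bibitem[Mu]{Mu} F. Muro, \emph{Homotopy theory of nonsymmetric operads}, Algebr. Geom. Topol. 11 (2011).
\bibitem[PP]{PP} A. M. Perelomov and V. S. Popov, \emph{Casimir operators for $U(n)$ and $SU(n)$}, Soviet J. Nuclear Phys. 3 (1966).
\bibitem[Sa]{Sa} P. Salvatore, \emph{Planar non-formality of the little discs operad in characteristic two}, arXiv:1807.11671.
\bibitem[Si]{Si} D. Sinha, \emph{Operads and knot spaces}, J. Amer. Math. Soc. 19 (2006).
\bibitem[Ta]{Ta} D. Tamarkin, \emph{Formality of chain operad of little discs}, Lett. Math. Phys. 66 (2003).
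\bibitem[Tu1]{Tu1} V. Turchin, \emph{On the other side of the bialgebra of chord diagrams}, J. Knot Theory Ramifications 16 (2007).
\bibitem[Tu2]{Tu2} V. Turchin, \emph{What is one-term relation for higher homology of long knots}, Mosc. Math. J. 6 (2006).
\bibitem[VG]{VG} A. N. Varchenko and I. M. Gelfand, \emph{Heaviside functions of a configuration of hyperplanes}, Funct. Anal. Appl. 21 (1987).
\bibitem[Va]{Va} V. A. Vassiliev, \emph{Cohomology of knot spaces}, Adv. Soviet Math. 1 (1990).
\bibitem[Vo]{Vo} P. Vogel, \emph{Algebraic structures on modules of diagrams}, J. Pure Appl. Algebra 215 (2011).
\bibitem[Wi]{Wi} T. Willwacher, \emph{M. Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra}, Invent. Math. 200 (2015).
\end{thebibliography}

\end{document}
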